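\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{propn}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{remark}[thm]{Remark}
\newtheorem{question}[thm]{Question}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\A}{\mathcal A}
\newcommand{\C}{\mathcal C}
\newcommand{\vp}{\varphi}
\newcommand{\vt}{\vartheta}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\tilde O}

\begin{document}
\title{\bf An invariance principle for the random $d$-process\\ in its critical window}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The random $d$-process adds uniformly random edges to $n$ vertices, subject to every degree remaining at most $d$. We determine its critical window for every $d\ge3$. The window has width $n^{2/3}$. Inside it the rescaled components converge, as measured metric spaces, to the continuum limit of the critical Erd\H os--R\'enyi graph, and their sizes evolve as the standard multiplicative coalescent. The same holds, whenever there is a phase transition, if edges are chosen with probability proportional to a product of Lipschitz functions of the two degrees. The proof explores an additive martingale in depth-first order, an idea introduced by Powell for branching diffusions.
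\end{abstract}

\section{Introduction}

We consider random graph processes in which the current degrees govern the arrival of new edges. Fix a finite set of types, and for each type $i$ a function $a^i:\{0,1,\dots\}\to[0,\infty)$ with
\begin{equation}\label{lip}
a^i(0)>0\qquad\text{and}\qquad |a^i(k+1)-a^i(k)|\le A\quad\text{for all }k .
\end{equation}
Assign types to $n$ vertices so that type $i$ has proportion $p_i+O(n^{-1/2})$, where $p_i>0$. A vertex of type $i$ and degree $k$ has \emph{weight} $a^i(k)$. Let $G_0$ be the empty graph. To obtain $G_{m+1}$ from $G_m$, join two distinct non-adjacent vertices, chosen with probability proportional to the product of their weights. The process stops if all such products vanish.

Our main example is the \emph{random $d$-process}, which has one type and $a(k)=1_{\{k<d\}}$. Others are the process with unequal degree bounds, and the nonlinear attachment rules $a(k)=(k+1)^\gamma$ with $\gamma\le1$.

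To describe the critical point, take a pure birth process started from $0$, which has type $i$ with probability $p_i$ and then jumps from $k$ to $k+1$ at rate $a^i(k)$. Let $Z$ be its set of jump times, and let $r(s)$ and $r_2(s,u)$ be the densities of the first two factorial moment measures of $Z$. On $L^2([0,\theta],r(s)ds)$ define
\[
T_\theta f(s)=\frac1{r(s)}\int_0^\theta r_2(s,u)f(u)\,du .
\]
We assume throughout that
\begin{equation}\label{super}
\|T_\theta\|>1\quad\text{for some }\theta .
\end{equation}
Testing with $f=1$ shows that this holds if $\E[|Z|(|Z|-2)]\in(0,\infty]$. In particular it holds for the $d$-process with $d\ge3$ and for the attachment rules above. There is then a unique $\theta_*$ with $\|T_{\theta_*}\|=1$ (Lemma \ref{spec}). Let $\vp>0$ be the corresponding eigenfunction, of unit norm. With $Z_*=Z\cap[0,\theta_*]$, put
\[
m_c=\tfrac12\E|Z_*|,\qquad \alpha=\E\sum_{x\in Z_*}\vp(x),\qquad
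\beta=\E\sum_{\substack{x,y,z\in Z_*\\ \text{distinct}}}\vp(x)\vp(y)\vp(z).
\]
For $\lambda\in\mathbb R$ write
\[
m(\lambda)=\lfloor m_cn+\lambda n^{2/3}\rfloor,\qquad \lambda'=2\vp(\theta_*)^2\beta^{-2/3}\lambda .
\]

The limit is the one found for the Erd\H os--R\'enyi graph in \cite{Ald,ABG}. Let $B$ be a Brownian motion, and set
\[
W^\lambda(x)=B(x)+\lambda x-x^2/2,\qquad Y^\lambda(x)=W^\lambda(x)-\inf_{[0,x]}W^\lambda .
\]
Let $\mathcal P$ be an independent Poisson process of unit intensity on $[0,\infty)^2$. On the $k$th longest excursion interval of $Y^\lambda$, form the real tree with height function $2Y^\lambda$, carrying the image of Lebesgue measure. For each $(x,y)\in\mathcal P$ with $x$ in this interval and $y\le Y^\lambda(x)$, glue $x$ to its ancestor at height $2y$. Call the resulting space $\mathcal M^\lambda_k$. Its \emph{surplus} is the number of gluings. The surplus of a connected graph is its number of edges minus its number of vertices, plus one.

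\begin{thm}\label{main}
Assume \eqref{lip} and \eqref{super}, and fix $\lambda\in\mathbb R$. List the components $\C_1,\C_2,\dots$ of $G_{m(\lambda)}$ in decreasing order of size. Give each edge length $\beta^{2/3}n^{-1/3}$ and each vertex mass $\alpha^{-1}\beta^{1/3}n^{-2/3}$. Then, as $n\to\infty$,
\[
(\C_k)_{k\ge1}\longrightarrow(\mathcal M_k^{\lambda'})_{k\ge1}
\]
in distribution, for the product of the Gromov--Hausdorff--Prokhorov topologies. Jointly with this, each surplus converges, and the sequence of total masses converges in $\ell^2$.
\end{thm}

We also identify the dynamics. In the multiplicative coalescent, blocks of masses $x$ and $y$ merge at rate $xy$. The \emph{standard} multiplicative coalescent $(\mathbf x(\lambda))_{\lambda\in\mathbb R}$ is the version whose state at time $\lambda$ has the law of the ordered excursion lengths of $Y^\lambda$ \cite{Ald}. Let $\mathbf x^n(\lambda)$ be the sequence of masses in Theorem \ref{main}.

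\begin{thm}\label{coal}
The finite-dimensional distributions of the $\ell^2$-valued process $(\mathbf x^n(\lambda))_{\lambda\in\mathbb R}$ converge to those of $(\mathbf x(\lambda'))_{\lambda\in\mathbb R}$.
\end{thm}

The graphs $G_m$ increase with $m$, and the longest excursion of $Y^\lambda$ tends in probability to $0$ as $\lambda\to-\infty$ and to $\infty$ as $\lambda\to\infty$. Theorem \ref{main} therefore locates the window exactly.

\begin{cor}
Consider the $d$-process with $d\ge3$ after $m_cn+\lambda_nn^{2/3}$ steps. In probability, $n^{-2/3}|\C_1|$ tends to $0$ if $\lambda_n\to-\infty$ and to $\infty$ if $\lambda_n\to\infty$. If $\lambda_n$ is bounded, then $\C_1$ has size of order $n^{2/3}$ and diameter of order $n^{1/3}$.
\end{cor}

\begin{remark}
For the $d$-process, $Z$ consists of the first $d$ points of a Poisson process. So $r(s)=\Pp(\mathrm{Poi}(s)\le d-1)$ and $r_2(s,u)=\Pp(\mathrm{Poi}(s\vee u)\le d-2)$. For $a\equiv1$ we get $\theta_*=\alpha=\beta=1$, $m_c=1/2$ and $\lambda'=2\lambda$, which are the Erd\H os--R\'enyi values.
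\end{remark}

\subsection{Context}

Ruci\'nski and Wormald \cite{RW92} analysed the $d$-process in answer to a question of Erd\H os about its final graph, and Wormald \cite{Wor} raised the problem of its phase transition. Ben-Naim and Krapivsky \cite{BK} computed the threshold non-rigorously. Warnke and Wormald established the emergence of a giant component; see the account in \cite{RSW}. R\'ath, Sz\H oke and Warnke \cite{RSW} identified the local limit as a multi-type branching process and characterised the critical time spectrally. That paper is the closest earlier work, and we claim no novelty for the location of the threshold of the $d$-process. These results concern $tn$ steps with $t$ fixed. To our knowledge, even the width of the window and the order of the largest critical component were not known for any $d\ge3$.

Affine weights are special. For $a(k)=(d-k)_+$, and for the rule $a(k)=k+\delta$ of Pittel \cite{Pit}, the graph is essentially uniform given its degrees \cite{JW}. The theory of the critical configuration model \cite{NP,Rio,BS} is then available. This reduction fails in general, because the time at which an edge arrives carries information about both its endpoints. Indeed, Molloy, Surya and Warnke \cite{MSW} proved that the process with unequal degree bounds ends far from uniform.

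The Erd\H os--R\'enyi limit is known for component sizes under bounded-size rules \cite{BBW}, and for many inhomogeneous graphs with independent edges \cite{BBSW,BBBSW,HS}. In those models there is a natural conditioning under which the edges that create large components arrive independently. In the $d$-process any edge can saturate a vertex, and so can exclude later edges.

Our argument uses the product form of the rule, which leaves the following open.

\begin{question}
Does Theorem \ref{main} extend to rules in which two vertices are joined at a rate given by a general symmetric function of their degrees?
\end{question}

\subsection{Organisation of the Paper and Main Ideas}

The central idea is due to Powell \cite{Pow}. For a critical branching diffusion, she sums the first eigenfunction over the individuals waiting to be visited by a depth-first search. This gives a martingale which replaces the \L ukasiewicz path. A law of large numbers makes its bracket linear, and ergodicity along ancestral lines makes it proportional to the height. Related invariance principles for trees appear in \cite{HP,CL}, and eigenvector weights guide a percolation exploration in \cite{CMW}. We apply the idea in a finite graph, with the arrival time of an edge in the role of spatial position.

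The graph is not a branching process, and the difference matters: it produces the parabola in $W^\lambda$. We therefore need the law of each step of the search up to an error $o(n^{-1/3})$. In Section \ref{prelim} we compare the process with $n$ independent birth processes whose jumps are paired off in chronological order. This is a continuous-time form of the balls-in-bins model of \cite{RW23}. In Section \ref{cond} we condition on all arrival times, and find the law of one step by exchanging the endpoints of two half-edges. Switchings were applied to degree-restricted processes, for another purpose, in \cite{MSW}.

Section \ref{conv} proves Theorem \ref{main}. The laws of large numbers needed there come from further depth-first martingales, built from solutions of a Poisson equation. Section \ref{dyn} deduces Theorem \ref{coal}.

\section{Preliminaries}\label{prelim}

Constants $c,C$ do not depend on $n$. We put $\Delta=(\log n)^2$ and write $\tO(x)$ for $O(x(\log n)^C)$. ``With high probability'' means with probability tending to one.

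\subsection{Histories and Spectral Theory}

A \emph{history} on $[0,\theta]$ is a finite set $z\subset[0,\theta]$ together with a type, which we suppress. We write $z+s$ and $z-s$ for the addition and removal of a point, and $k_z(t)=|z\cap[0,t]|$. Let $dz$ be the measure that gives weight $p_i$ to type $i$, and equals $1/k!$ times Lebesgue measure on $[0,\theta]^k$ on sets of size $k$. Then
\begin{equation}\label{mecke}
\int\sum_{u\in z}F(u,z-u)\,dz=\int_0^\theta\!\!\int F(u,z)\,dz\,du .
\end{equation}
The density of $Z\cap[0,\theta]$ with respect to $dz$ is
\[
j_\theta(z)=a(0)\cdots a(|z|-1)\exp\Big(-\int_0^\theta a(k_z(t))\,dt\Big).
\]
Thus $r(s)=\int j_\theta(z+s)\,dz$ and $r_2(s,u)=\int j_\theta(z+s+u)\,dz$ whenever $s,u\le\theta$. Moving one point has a simple effect:
\begin{equation}\label{move}
j_\theta(z+s)=R(s,u,z)\,j_\theta(z+u),\qquad
R(s,u,z):=\exp\int_u^s\big[a(k_z(t)+1)-a(k_z(t))\big]dt .
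\end{equation}
By \eqref{lip}, on bounded time intervals $R$ is bounded away from $0$ and $\infty$. It is also Lipschitz in $s$, in $u$, and in the position of each point of $z$. These bounds are uniform in $z$. Comparison with a linear birth process shows that $|Z\cap[0,\theta]|$ has an exponential tail.

Put $K(s,u)=r_2(s,u)/(r(s)r(u))$.

\begin{lemma}\label{spec}
The kernel $K$ is symmetric, strictly positive and locally Lipschitz. The norm $\|T_\theta\|$ is a simple eigenvalue with a positive eigenfunction. It is continuous and strictly increasing in $\theta$, and tends to $0$ as $\theta\downarrow0$. Moreover $\beta>0$.
\end{lemma}

\begin{proof}
If no type can jump three times, then $T_\theta1\le1$, and the Schur test contradicts \eqref{super}. So some type has $a(0),a(1),a(2)>0$, which gives $K>0$. The Lipschitz property follows from \eqref{move}. Hence $T_\theta$ is self-adjoint, Hilbert--Schmidt and positivity improving, and the Perron--Frobenius theorem applies. Continuity, and the limit at $0$, hold in Hilbert--Schmidt norm. Strict monotonicity holds because $T_\theta$ is a compression of $T_{\theta'}$ for $\theta<\theta'$, and the top eigenfunction of $T_{\theta'}$ is positive everywhere. Finally $\beta>0$ because $\Pp(|Z_*|\ge3)>0$.
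\end{proof}

From now on all times lie in $[0,\bar\theta]$, where $\bar\theta=\theta_*+1$. We write $T=T_{\theta_*}$ and $\langle F\rangle=\int_0^{\theta_*}F(s)r(s)\,ds$. The formula for $Tf(s)$ makes sense for all $s\le\bar\theta$. So $\vp=T\vp$ extends to a Lipschitz function on $[0,\bar\theta]$ that is bounded below by a positive constant.

If $F$ is Lipschitz and $\langle\vp F\rangle=0$, then the Poisson equation
\begin{equation}\label{poisson}
u-Tu=F\quad\text{on }[0,\bar\theta]
\end{equation}
has a Lipschitz solution. Indeed, the Fredholm alternative gives a solution on $[0,\theta_*]$, and $u=F+Tu$ extends it.

\subsection{Palm Laws}

Let $\Pi_s$ be the probability measure $j_{\bar\theta}(z+s)\,dz/r(s)$, and let $\Pi_s^\theta$ be its image under $z\mapsto z\cap[0,\theta]$. For $s\le\theta$ this image is $j_\theta(z+s)\,dz/r(s)$.

A \emph{test function} is a measurable $f(s,z)$ such that both $|f(s,z)|$ and its Lipschitz constant in $s$ are at most $C(1+|z|)^q$, for some $C$ and $q$. We write $\Pi_s^\theta f=\int f(s,z)\Pi_s^\theta(dz)$.

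This quantity is bounded, and Lipschitz in $s$ and $\theta$. To see this, note that by \eqref{move} the integral $\int(2+|z|)^qj_{\bar\theta}(z+s)\,dz$ is at most a constant times its average over $s$. That average is finite by \eqref{mecke}. The same applies to $\int(2+|z|)^qj_{\bar\theta}(z+s+u)\,dz$, and integrating this over $u\in[\theta,\theta']$ bounds the effect of changing $\theta$ to $\theta'$.

Define
\[
\Phi(z)=\sum_{x\in z}\vp(x),\qquad \mu(ds)=\alpha^{-1}\vp(s)r(s)1_{\{s\le\theta_*\}}ds,\qquad v(s)=\Pi_s^{\theta_*}(\Phi-\vp(s))^2 .
\]
The eigenvalue equation says that $\Pi_s^{\theta_*}\Phi=\vp(s)$. We shall use the identities
\begin{equation}\label{ident}
\int\mu(ds)K(s,u)=\frac{\vp(u)}\alpha,\qquad \mu(v)=\frac\beta\alpha .
\end{equation}
The first is again the eigenvalue equation. For the second, expand $\Phi^2$ and use $\langle\vp\, T(\vp^2)\rangle=\langle\vp^3\rangle$.

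For a test function $f$ put $\hat\mu(f)=\int\mu(ds)\Pi_s^{\theta_*}f$. By \eqref{mecke}, if $f(s,z)=g(z+s)$ then
\begin{equation}\label{bias}
\hat\mu(f)=\alpha^{-1}\E[\Phi(Z_*)g(Z_*)].
\end{equation}

\subsection{Change of Measure}

Fix $\lambda$ and let $m=m(\lambda)$. Orient each edge at random, and write the $l$th edge as $(\sigma(2l-1),\sigma(2l))$. We call the indices $b\in\{1,\dots,2m\}$ \emph{slots}. Slots $2l-1$ and $2l$ are \emph{mates}, and $\bar b$ denotes the mate of $b$. Let $w_b$ be the total weight of the vertices when degrees are counted using only the first $b$ slots.

Given $\sigma$, attach times $0=\tau_0<\tau_1<\dots<\tau_{2m}=:\vt$ to the slots, where the increments $\tau_b-\tau_{b-1}$ are independent exponentials of rates $w_{b-1}$. Let $\Pp$ be the law of $(\sigma,\tau)$. The history of a vertex is its type together with the times of its slots. We write $z_b$ for the history of $\sigma(b)$ with the point $\tau_b$ removed.

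Under a second law $\Q$, the vertices run independent birth processes according to their types. Here $\tau_b$ is the time of the $b$th jump, and $\sigma(b)$ is the vertex that makes it. The law of $\tau$ given $\sigma$ is the same under $\Pp$ and $\Q$. Comparing transition probabilities shows that, on the event that $m$ steps are completed, $d\Pp/d\Q$ equals
\begin{equation}\label{L}
L(\sigma)=1_{\{\text{the graph is simple}\}}\prod_{l=1}^m\frac{w_{2l-2}\,w_{2l-1}}{w_{2l-2}^2-D_{l-1}},
\qquad D_l=\sum_xa_x^2+2\sum_{\{x,y\}\in G_l}a_xa_y ,
\end{equation}
where $a_x$ is the weight of $x$ in $G_l$. Consequently
\begin{equation}\label{gibbs}
\Pp(\sigma\mid\tau)\ \propto\ L(\sigma)\prod_{x}j_\vt(\text{history of }x).
\end{equation}

\begin{lemma}\label{good}
Let $f$ be a test function. Outside an event of $\Pp$-probability $O(e^{-c\Delta})$, the following hold.
\begin{enumerate}
\item[(a)] The process completes $m$ steps, and all degrees are at most $\Delta$. We have $w_b\ge cn$ and $D_l\le Cn$ throughout, and $w_{2m}=nr(\theta_*)+\tO(n^{2/3})$.
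\item[(b)] $\vt=\theta_*+2\lambda n^{-1/3}/r(\theta_*)+O(n^{-2/5})$, and consecutive slot times differ by at most $\Delta/n$.
\item[(c)] Uniformly in $s\in[0,\vt]$,
\[
\sum_{e=1}^{2m}R(s,\tau_e,z_e)f(s,z_e)=n\vt\,r(s)\,\Pi_s^\vt f+\tO(\sqrt n).
\]
\end{enumerate}
The constants depend on $f$ only through its constants $C,q$.
\end{lemma}

\begin{proof}
Work first under $\Q$, discarding events of probability $O(e^{-c\Delta})$. No vertex jumps more than $\Delta$ times before $\bar\theta$, so Hoeffding's inequality applies, after truncation, to sums over vertices.

It shows that at least $cn$ vertices make no jump before $\bar\theta$, and that $\sum_x(1+\deg x)^3\le Cn$ at time $\bar\theta$. It also shows that the number of jumps by a fixed time $\theta$ is $n\int_0^\theta r+\tO(\sqrt n)$, which gives the estimate for $\vt$. The total jump rate therefore stays between $cn$ and $Cn$. Hence gaps are at most $\Delta/n$, and each interval of length $1/n$ contains at most $\Delta$ jumps. Since $D_l\le\sum_x(1+\deg x)a_x^2$, we have $D_l\le Cn$. Since $\E a(|Z_*|)=r(\theta_*)$, and $\tO(n^{2/3})$ jumps fall between $\theta_*$ and $\vt$, we get the estimate for $w_{2m}$.

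For (c), replace $\vt$ by a deterministic $\theta\ge s$. The sum is then a sum of independent contributions of the vertices. By \eqref{mecke} and \eqref{move}, its mean is $n\theta r(s)\Pi_s^\theta f+O(\sqrt n)$. Apply Hoeffding's inequality on a grid of pairs $(s,\theta)$ with mesh $1/n$. Between grid points the sum and its mean vary by $\tO(1)$, so the estimate is uniform. It therefore holds at $\theta=\vt$.

To pass to $\Pp$, stop at the first step after which $w\ge cn$ or $\sum_x(1+\deg x)^3\le Cn$ fails. Up to and including that step the process cannot get stuck, and each factor in \eqref{L} is $1+O(1/n)$. The likelihood ratio of the stopped process is thus bounded. It follows that $\Pp(E)\le C\Q(E)+O(e^{-c\Delta})$ for every event $E$.
\end{proof}

\subsection{The Depth-First Exploration}

We reveal all the times $\tau_b$ at the outset, and then discover vertices one at a time. A slot is \emph{free} while its vertex is undiscovered. We maintain a stack of free slots, initially empty. Step $t=0,1,\dots$ runs as follows.
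\begin{enumerate}
\item If the stack is empty, choose uniformly an edge with both slots free, and push both slots. This edge is a \emph{root}.
\item Pop the top slot $b_t$. Reveal the vertex $\sigma(b_t)$ and all its slots. Put $s_t=\tau_{b_t}$, and abbreviate $z_{b_t}$ to $z_t$.
\item Go through the other slots $e$ of this vertex in uniformly random order. If $e$ is on the stack, delete it and record a \emph{collision}. Otherwise push $\bar e$.
\end{enumerate}
Each component with at least two vertices is explored during one interval of steps. The length of that interval is its size, and the number of collisions in it is its surplus.

Let $\F_t$ record the times, steps $0,\dots,t-1$, and the identity of $b_t$. Given $\F_t$, the law of $\sigma$ is \eqref{gibbs}, restricted to assignments that agree with what has been revealed and give no free slot to a discovered vertex.

Each argument below uses a finite list of test functions, including $1$, together with the family
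\[
h_s(s',z)=\sum_{u\in z}R(s,u,z+s'-u),\qquad s\in[0,\bar\theta].
\]
Let $\G$ be the event that Lemma \ref{good} holds for all of these. A grid in $s$ deals with the family, so $\Pp(\G^c)=O(e^{-c\Delta})$.

Fix $x_0>0$. Let $\zeta$ be the smaller of $\lceil x_0n^{2/3}\rceil$ and the first $t$ with $\Pp(\G^c\mid\F_t)>\exp(-(\log n)^{3/2})$. By Doob's inequality, $\zeta=\lceil x_0n^{2/3}\rceil$ with high probability. If $t<\zeta$, then Lemma \ref{good}(b) holds and all discovered vertices have degree at most $\Delta$. For such $t$, we may also ignore $\G^c$ when taking conditional expectations of quantities bounded by a power of $n$.

\section{The Conditioned System}\label{cond}

In this section $t<\zeta$, $b$ is any free slot chosen $\F_t$-measurably, and $s=\tau_b$. For a free slot $e$, let $\sigma^{be}$ be $\sigma$ with the values at $b$ and $e$ exchanged. Put
\[
R_e=R(s,\tau_e,z_e),\qquad \varrho_e=\frac{L(\sigma^{be})}{L(\sigma)},\qquad J_e=1_{\{\sigma(e)\ne\sigma(b),\ 1/2\le\varrho_e\le2\}} .
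\]

\begin{lemma}\label{switch}
For every $\F_t$-measurable function $f$ of a history,
\begin{equation}\label{sw}
\E\Big[f(z_b)\sum_{e\text{ free}}J_eR_e\ \Big|\ \F_t\Big]=\E\Big[\sum_{e\text{ free}}J_e\varrho_eR_ef(z_e)\ \Big|\ \F_t\Big].
\end{equation}
On $\G$, all but $O(\Delta^2)$ free slots $e$ satisfy $J_e=1$ and $\varrho_e=1+O(\Delta^2/n)$.
\end{lemma}

\begin{proof}
Fix $e$. The map $\sigma\mapsto\sigma^{be}$ is an involution on the assignments compatible with $\F_t$ that have $J_e=1$. It exchanges $z_b$ and $z_e$, and inverts $\varrho_e$. By \eqref{gibbs} and \eqref{move},
\[
\Pp(\sigma\mid\F_t)\,R_e\ \propto\ L(\sigma)\,j_\vt(z_b+s)\,j_\vt(z_e+s)\prod_{x\ne\sigma(b),\sigma(e)}j_\vt(\text{history of }x).
\]
Apart from $L(\sigma)$, the right side is invariant under the involution. Changing variables and summing over $e$ gives \eqref{sw}.

Now work on $\G$. Exclude the $O(\Delta^2)$ slots $e$ for which $\sigma(e)$ or $\sigma(\bar e)$ is within distance one of $\{\sigma(b),\sigma(\bar b)\}$. For the remaining $e$ the switched graph is simple. Write the $l$th factor of \eqref{L} as
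\[
\frac{1+\delta_l/w_{2l-2}}{1-D_{l-1}/w_{2l-2}^2},\qquad \delta_l=w_{2l-1}-w_{2l-2}\in[-A,A].
\]
At any stage, the switch alters two degrees by at most one and replaces at most two edges. So it changes each $w$ by at most $2A$ and each $D$ by $O(\Delta^2)$. It changes $\delta_l$ only if slot $2l-1$ belongs to $\sigma(b)$ or $\sigma(e)$, which happens for at most $2\Delta$ values of $l$. Since $w\ge cn$ and $D\le Cn$, the total change in $\log L$ is $O(m\Delta^2/n^2+\Delta/n)$.
\end{proof}

The next proposition is all that we need to know about one step. Write $Z_i=z_i+s_i$ for the history of the vertex found at step $i$.

\begin{propn}\label{step}
The following hold uniformly in $t<\zeta$ and $b$.

(i) For each test function $f$ in use,
\begin{equation}\label{fine}
\E[f(s,z_b)\mid\F_t]=\Pi_s^\vt f-\frac1{n\vt r(s)}\sum_{i<t}\sum_{u\in Z_i}R(s,u,Z_i-u)\big(f(s,Z_i-u)-\Pi_s^\vt f\big)+\tO(n^{-1/2}).
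\end{equation}
In particular,
\begin{equation}\label{coarse}
\E[f(s,z_b)\mid\F_t]=\Pi_s^{\vt}f+\tO(n^{-1/3})=\Pi_s^{\theta_*}f+\tO(n^{-1/3}).
\end{equation}

(ii) Let $\A\not\ni b$ be an $\F_t$-measurable set of free slots, and let $\xi$ be the number of its slots that belong to $\sigma(b)$. Then
\[
\E[\xi\mid\F_t]=\frac1n\sum_{e\in\A}K(s,\tau_e)+\tO\big(n^{-1}+|\A|n^{-4/3}\big),\qquad
\E[\xi(\xi-1)\mid\F_t]=\tO\big((1+|\A|)^2n^{-2}\big).
\]
\end{propn}

\begin{proof}
(i) Let $B(f)$ be the part of the sum in Lemma \ref{good}(c) that comes from slots of discovered vertices. It is $\F_t$-measurable and of size $\tO(n^{2/3})$. By Lemmas \ref{good} and \ref{switch}, on $\G$ we have
\begin{align}
\sum_{e\text{ free}}J_eR_e&=n\vt r(s)-B(1)+\tO(\sqrt n),\label{den}\\
\sum_{e\text{ free}}J_e\varrho_eR_ef(s,z_e)&=n\vt r(s)\Pi_s^\vt f-B(f)+\tO(\sqrt n).\notag
\end{align}
Insert these in \eqref{sw} and divide. Expanding the quotient to first order leaves an error $\tO(n^{-2/3})$ and gives \eqref{fine}. The double sum in \eqref{fine} is $\tO(n^{2/3})$, and $\vt-\theta_*=O(n^{-1/3})$, so \eqref{coarse} follows.

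(ii) Apply \eqref{sw} with $f(z)$ equal to the number of slots of $\A$ whose times lie in $z$. By \eqref{den}, the left side is
\[
n\vt r(s)\big(1+\tO(n^{-1/3})\big)\E[\xi\mid\F_t]+o(1).
\]
On the right side, exchanging the order of summation gives
\[
\sum_{e\text{ free}}R_ef(z_e)=\sum_{e'\in\A}h_s(\tau_{e'},z_{e'}).
\]
On $\G$, the factors $J_e\varrho_e$ change this sum by $\tO(1+|\A|/n)$. By \eqref{mecke} and \eqref{move}, $\Pi_{s'}^\vt h_s=\vt\,r_2(s,s')/r(s')$. Applying \eqref{coarse} to each slot $e'$ proves the first claim.

For the second, use $f(f-1)$ in \eqref{sw}. On $\G$, the sum on the right is at most $C\Delta\sum_{e'\in\A}f(z_{e'})$. By the first claim, applied to $e'$ and $\A\setminus\{e'\}$, each $f(z_{e'})$ has conditional mean $\tO((1+|\A|)/n)$.
\end{proof}

\section{Convergence to the Continuum Random Graph}\label{conv}

\subsection{Martingale Convergence}

For a Lipschitz function $u$ on $[0,\bar\theta]$ define
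\[
X_t(u)=\sum_{i<t}\Big(\sum_{x\in z_i}u(x)-u(s_i)\Big).
\]
The process $X_t(\vp)$ is our version of Powell's depth-first martingale. Let $S_t(u)$ be the sum of $u(\tau_e)$ over the stack after $t$ steps. Let $I_t(u)$ be the same sum over the slots of the roots chosen in those steps, and let $N_t$ be the number of collisions in those steps.

The times of two mates differ by at most $\Delta/n$. Hence, with high probability, for all $t\le\zeta$,
\begin{equation}\label{stack}
S_t(u)=X_t(u)+I_t(u)-2\sum_{\text{collisions}}u(\tau_e)+\tO(n^{-1/3}),
\end{equation}
where the sum is over the $N_t$ deleted slots $e$. By \eqref{coarse}, the increments of $X(u)$ have conditional means $(Tu-u)(s_i)+\tO(n^{-1/3})$ and bounded conditional second moments. Doob's inequality then gives, with high probability,
\begin{equation}\label{rough}
\max_{t\le\zeta}\Big|X_t(u)-\sum_{i<t}(Tu-u)(s_i)\Big|=\tO(n^{1/3}).
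\end{equation}

\begin{lemma}\label{lln}
With high probability, up to step $\zeta$, the size of the stack and the number of roots are $\tO(n^{1/3})$, and $N_\zeta=\tO(1)$. For every test function $f$, with high probability,
\[
\max_{t\le\zeta}\Big|\sum_{i<t}f(s_i,z_i)-t\hat\mu(f)\Big|=\tO(n^{1/3}).
\]
\end{lemma}

\begin{proof}
Since $T\vp=\vp$, \eqref{rough} gives $\max_t|X_t(\vp)|=\tO(n^{1/3})$. If the current component was started at step $t'$, then \eqref{stack} gives $S_t(\vp)\le X_t(\vp)-X_{t'}(\vp)+C$. As $\vp\ge c$, this bounds the size of the stack.

While that bound holds, Proposition \ref{step}(ii) shows that each step has $\tO(n^{-2/3})$ collisions in conditional mean. Markov's inequality gives $N_\zeta=\tO(1)$. Now \eqref{stack} bounds $I_t(\vp)$, and hence the number of roots. It follows from \eqref{stack} that $\max_t|X_t(u)|=\tO(n^{1/3})$ for every Lipschitz $u$.

Let $F(s)=\Pi_s^{\theta_*}f$, and solve \eqref{poisson} with right side $F-\mu(F)$. Then \eqref{rough} shows that $\sum_{i<t}(F(s_i)-\mu(F))=\tO(n^{1/3})$. Finally, $\sum_{i<t}(f(s_i,z_i)-F(s_i))=\tO(n^{1/3})$ by \eqref{coarse} and Doob's inequality.
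\end{proof}

Set $n_1=\alpha\beta^{-1/3}n^{2/3}$.

\begin{propn}\label{inv}
In distribution, uniformly on compact sets of $x$,
\[
(\beta n)^{-1/3}\big(X_{\lfloor xn_1\rfloor}(\vp),\ S_{\lfloor xn_1\rfloor}(\vp),\ I_{\lfloor xn_1\rfloor}(\vp)\big)\longrightarrow\Big(W^{\lambda'}(x),\ Y^{\lambda'}(x),\ -\inf_{[0,x]}W^{\lambda'}\Big).
\]
\end{propn}

\begin{proof}
Decompose $X_t(\vp)$ into a martingale and a predictable part. By \eqref{coarse}, the conditional variance of step $t$ is $v(s_t)+o(1)$, and its conditional fourth moment is bounded. By Lemma \ref{lln} and \eqref{ident}, the bracket is $t\beta/\alpha+o(n^{2/3})$, uniformly and in probability. The martingale central limit theorem shows that the rescaled martingale converges to $B$.

For the predictable part we apply \eqref{fine} to $\Phi$. Lemma \ref{good}(b) gives
\[
\Pi_s^\vt\Phi-\vp(s)=\frac1{r(s)}\int_{\theta_*}^\vt r_2(s,u)\vp(u)\,du=2\lambda n^{-1/3}\vp(\theta_*)K(s,\theta_*)+o(n^{-1/3}).
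\]
By Lemma \ref{lln} and \eqref{ident}, these terms add up over $t$ steps to
\begin{equation}\label{lin}
2\lambda\alpha^{-1}\vp(\theta_*)^2\,tn^{-1/3}+o(n^{1/3}).
\end{equation}

In the double sum in \eqref{fine}, we may replace $\Pi_s^\vt\Phi$ by $\vp(s)$ at a cost $\tO(n^{1/3})$. The sum then becomes $\sum_{i<t}g_s(Z_i)$, where
\[
g_s(z)=\sum_{u\in z}R(s,u,z-u)\big(\Phi(z-u)-\vp(s)\big).
\]
For fixed $s\le\theta_*$, the map $(s',z)\mapsto g_s(z+s')$ is a test function. By \eqref{bias}, \eqref{mecke} and \eqref{move}, its mean under $\hat\mu$ is
\[
\frac1\alpha\int_0^{\theta_*}\!\!\int\big(\Phi(z)+\vp(u)\big)\big(\Phi(z)-\vp(s)\big)j_{\theta_*}(z+s)\,dz\,du=\frac{\theta_*r(s)v(s)}\alpha .
\]
Here the term containing $\vp(u)$ vanishes because $\Pi_s^{\theta_*}\Phi=\vp(s)$.

We also have $|g_s(z)-g_{s'}(z)|\le C|s-s'|(1+|z|)^2$. Apply Lemma \ref{lln} to $(2+|z|)^2$, and to $g_s$ for $s$ in an arbitrarily fine finite net. This gives, in probability,
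\[
\sum_{i<t}g_s(Z_i)=t\,\theta_*r(s)v(s)/\alpha+o(n^{2/3})
\]
uniformly in $t\le\zeta$ and $s\le\vt$. The second term of \eqref{fine} at step $t$ is therefore $-tv(s_t)/(\alpha n)+o(n^{-1/3})$. By Lemma \ref{lln} and summation by parts, these terms add up over $t$ steps to
\begin{equation}\label{quad}
-\beta t^2/(2\alpha^2n)+o(n^{1/3}).
\end{equation}
The error terms in \eqref{fine} add up to $\tO(n^{1/6})$. Setting $t=xn_1$ in \eqref{lin} and \eqref{quad}, and dividing by $(\beta n)^{1/3}$, yields $\lambda'x-x^2/2$.

Finally, $S_t(\vp)=X_t(\vp)+I_t(\vp)+\tO(1)$ is non-negative. The process $I_t(\vp)$ increases only at steps where $S_t(\vp)=0$, and then by $O(1)$. Hence $I_t(\vp)=-\min_{i\le t}X_i(\vp)+\tO(1)$, which gives the other two coordinates.
\end{proof}

\subsection{Connection with the Height Function}

Give the two slots of a root depth $0$. Give a slot $e$ pushed at step $t$ depth $H(e)=H(b_t)+1$, and call $b_t$ its parent. Put $H_t=H(b_t)$. For Lipschitz $u$ define
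\[
\psi_u(s)=\tfrac12\,\Pi_s^{\theta_*}\sum_{\substack{x,x'\in z\\ x\ne x'}}\vp(x)u(x'),\qquad \kappa(u)=\langle\vp\,\psi_u\rangle .
\]
The functional $\kappa$ is linear and bounded for the supremum norm, and $\kappa(\vp)=\beta/2$. Let $\A_t(\ell)$ be the set of slots of depth at most $\ell$ that are on the stack just after $b_t$ is popped.

\begin{propn}\label{height}
For every Lipschitz $u$, in probability,
\[
n^{-1/3}\max_{t<\zeta}\ \max_{\ell\ge0}\ \Big|\sum_{e\in\A_t(\ell)}u(\tau_e)-\kappa(u)(\ell\wedge H_t)\Big|\longrightarrow0 .
\]
\end{propn}

\begin{proof}
We attach a number $V(e)$ to each slot that is pushed. For the slots of a root, $V=0$. At step $t$, the points of $z_t$ are treated in a random order. If $e$ is pushed on account of $x\in z_t$, put
\[
V(e)=V(b_t)+y(x),\qquad y(x)=\sum_{x'\in z_t\text{ treated before }x}u(x')-\kappa(u).
\]
The slots of depth $k\ge1$ on the stack are those that were pushed together with, and beneath, the ancestor of $b_t$ at depth $k$, apart from those since deleted. So for integer $\ell$ the expression inside the absolute value equals $V(e)+O(1+N_\zeta)$, where $e$ is the ancestor of $b_t$ at depth $\ell\wedge H_t$.

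Fix $\eps>0$ and let $\eta=n^{-1/10}$. By the definition of $\kappa$ and \eqref{poisson}, there is a Lipschitz $\chi$ with
\[
\chi-T\chi=\psi_u-\kappa(u)\vp .
\]
For large $n$ we have $\vp+\eta\chi\ge c$. Give each slot on the stack the mass
\[
(\vp+\eta\chi)(\tau_e)\exp\big(\eta(V(e)-\eps H(e))\big).
\]
If a vertex of degree greater than $\Delta$ is ever found, set all later masses to zero. With high probability this does not happen.

Consider the total mass pushed in part 3 of step $t<\zeta$, divided by $\exp(\eta(V(b_t)-\eps H_t))$. It is at most
\[
1_{\{|z_t|\le\Delta\}}\sum_{x\in z_t}(\vp+\eta\chi)(x)\,e^{\eta(y(x)-\eps)}+\tO(1/n).
\]
Expand to first order in $\eta$, average over the random order, and use \eqref{coarse}. The conditional mean of this expression is
\[
\Big(\vp+\eta\big(T\chi+\psi_u-\kappa(u)\vp-\eps\vp\big)\Big)(s_t)+\tO(\eta^2+n^{-1/3})\ \le\ (\vp+\eta\chi)(s_t)
\]
for large $n$. Thus the mass pushed is, on average, no more than the mass popped. Deletions only lower the total mass, and each root adds at most $C$. By the maximal inequality for non-negative supermartingales, the total mass exceeds $n$ before step $\zeta$ with probability $O(n^{-1/3})$.

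Applying this to both $u$ and $-u$ shows that, with high probability, every slot pushed before step $\zeta$ satisfies
\[
|V(e)|\le\eps H(e)+Cn^{1/10}\log n .
\]
Take first $u=\vp$, $\ell=\infty$ and $\eps=\beta/4$. Proposition \ref{inv} then shows that $n^{-1/3}\max_{t<\zeta}H_t$ is tight. Letting $\eps\to0$ now proves the claim for every $u$.
\end{proof}

Put $n_2=2\beta^{-2/3}n^{1/3}$ and $\hat H(x)=H_{\lfloor xn_1\rfloor}/n_2$. Taking $u=\vp$ and $\ell=\infty$ gives
\begin{equation}\label{Hconv}
\hat H\longrightarrow Y^{\lambda'},
\end{equation}
jointly with the convergence in Proposition \ref{inv}.

\subsection{Surplus Edges}

Record a collision with the slot $e$ at step $t$ as the point $(t/n_1,H(e)/n_2)$.

\begin{propn}\label{surplus}
Jointly with Proposition \ref{inv} and \eqref{Hconv}, the recorded points converge to the points of $\mathcal P$ under the graph of $Y^{\lambda'}$, on bounded intervals of $x$.
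\end{propn}

\begin{proof}
Use Proposition \ref{step}(ii), and the bound $\tO(n^{1/3})$ on the stack. The conditional probabilities of two collisions in the same step add up to $o(1)$. The compensator of the number of points in $[0,x]\times[0,y]$ is
\[
\frac1n\sum_{t<xn_1}\ \sum_{e\in\A_t(yn_2)}K(s_t,\tau_e)+o(1).
\]
Apply Proposition \ref{height} to $K(s,\cdot)$, for $s$ in a fine net. Since $K$ is Lipschitz and the size of the stack is tight on the scale $n^{1/3}$, the inner sum is
\[
\kappa(K(s_t,\cdot))\,(yn_2\wedge H_t)+o(n^{1/3})
\]
uniformly in $t$, in probability.

By \eqref{ident}, the Lipschitz function $s\mapsto\kappa(K(s,\cdot))$ has $\mu$-mean $\kappa(\vp)/\alpha=\beta/(2\alpha)$. As $\hat H$ has a continuous limit, we may apply Lemma \ref{lln} on short blocks of steps. The compensator is therefore
\[
\frac{\beta n_1n_2}{2\alpha n}\int_0^x\big(y\wedge\hat H(x')\big)dx'+o(1)=\int_0^x\big(y\wedge\hat H(x')\big)dx'+o(1)
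\]
in probability.

At step $t$, now add the points of an independent unit Poisson process on $[t/n_1,(t+1)/n_1)\times(H_t/n_2,\infty)$. The compensator of the enlarged point process converges to Lebesgue measure. The rescaled martingale from Proposition \ref{inv} has a deterministic limiting bracket. Its jumps are $\tO(n^{-1/3})$ on $\G$, so its covariation with each point count tends to zero.

All the limiting characteristics are thus deterministic and continuous. By the convergence theorem for semimartingales whose limit has independent increments \cite[Chapter VIII, \S2]{JS}, the martingale and the enlarged point process converge to a Brownian motion and an independent unit Poisson process. The recorded points are those under $\hat H$, and almost surely no point of $\mathcal P$ lies on the graph of $Y^{\lambda'}$.
\end{proof}

\subsection{Proof of the Main Theorem}

\begin{proof}[Proof of Theorem \ref{main}]
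We use the following almost sure properties of $Y^{\lambda'}$; see \cite{Ald}. Its excursion lengths are distinct and square summable. Its zero set has measure zero. The running infimum of $W^{\lambda'}$ decreases strictly just before, and just after, each excursion.

\emph{Components found early.} By Skorokhod's representation, suppose that the convergences above hold almost surely. Let $(g,g')$ be an excursion interval. On compact subintervals of $(g,g')$ the stack is eventually non-empty, so a single component is being explored. By the convergence of $I(\vp)$, roots are chosen at rescaled times tending to $g$ and to $g'$. Hence some component $\C$ is explored during an interval that converges to $(g,g')$.

The edges through which the vertices of $\C$ were discovered form a spanning tree. In it, the vertices found at steps $t\le t'$ are at distance $H_t+H_{t'}-2\min_{[t,t']}H+O(1)$. By \eqref{Hconv}, this tree converges in the Gromov--Hausdorff--Prokhorov sense to the tree coded by $2Y^{\lambda'}$ on $(g,g')$. Here the factor $2$ arises because an edge has length $2/n_2$.

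A collision with $e$ at step $t$ adds an edge from the current vertex to its ancestor at depth $H(e)+O(1)$. By Proposition \ref{surplus}, the number of these edges converges. Their endpoints converge to the pairs of points glued in the definition of the limit. Gluing $k$ pairs of corresponding points multiplies the distortion of a correspondence by at most a constant depending on $k$; see \cite{ABGM}. So $\C$ converges to the glued space, together with its surplus.

The excursion intervals have full measure. Therefore, for fixed $x_0$,
\begin{equation}\label{small}
\begin{gathered}
\text{the components of size at most $\eps n^{2/3}$ completed before step $x_0n^{2/3}$}\\
\text{have total size $o(n^{2/3})$ in probability, as $n\to\infty$ and then $\eps\to0$.}
\end{gathered}
\end{equation}

\emph{The remaining components.} We argue as in Aldous's treatment of size-biased orderings \cite{Ald}. Generate the roots from an i.i.d.\ sequence of uniform edges, skipping any edge already explored. We have $-\inf_{[0,x]}W^{\lambda'}\to\infty$, and each root adds at most $C$ to $I(\vp)$. So for any fixed $M$, the components hit by the first $\lceil Mn^{1/3}\rceil$ samples are all completed before step $x_0n^{2/3}$, with probability tending to one as $n\to\infty$ and then $x_0\to\infty$.

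Given the graph, a component $\C$ with at least two vertices is hit with probability at least $1-\exp(-cM|\C|n^{-2/3})$. These events are negatively correlated.

Take $M=1$. The number of hit components larger than $\eps n^{2/3}$ is tight, because their total size is tight on the scale $n^{2/3}$. By Chebyshev's inequality, the number of all components larger than $\eps n^{2/3}$ is tight too. Taking $M$ large, we conclude that all of them are completed before step $x_0n^{2/3}$, with probability close to one when $x_0$ is large. This proves the convergence in the product topology.

For the convergence in $\ell^2$, let
\[
\Xi=n^{-4/3}\sum_{2\le|\C|\le\eps n^{2/3}}|\C|^2 ,
\]
and take $M=1$ again. Given the graph, consider $n^{-2/3}$ times the total size of the hit components in this range. Its mean is at least $c\,\Xi$, and its variance is at most $\eps$ times its mean. By \eqref{small} and Chebyshev's inequality, $\Xi\to0$ in probability as $n\to\infty$ and then $\eps\to0$. Isolated vertices contribute $O(n^{-1/3})$ to the sum of squared masses.
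\end{proof}

\section{The Dynamics: Proof of Theorem \ref{coal}}\label{dyn}

We use two results of Aldous \cite[Proposition 5 and Lemma 17]{Ald}. First, the multiplicative coalescent is a Feller process on decreasing sequences in $\ell^2$. Second, if the decreasing sequence $\mathbf y$ is obtained from $\tilde{\mathbf y}$ by adding blocks and merging blocks, then
\begin{equation}\label{l17}
\|\mathbf y-\tilde{\mathbf y}\|_2^2\le\|\mathbf y\|_2^2-\|\tilde{\mathbf y}\|_2^2 .
\end{equation}
As in the work of Bhamidi, Budhiraja and Wang \cite{BBW}, a one-sided comparison suffices once the marginals are known.

\begin{proof}[Proof of Theorem \ref{coal}]
Fix $\lambda_1<\dots<\lambda_q$ and $k\ge1$. Let $\C_1,\dots,\C_k$ be the largest components of $G_{m(\lambda_1)}$, and let $w(\C_i)$ be the total weight of the vertices of $\C_i$.

Apply Lemma \ref{lln} to $f(s,z)=a(|z|+1)$. We have $j_{\theta_*}(z+\theta_*)=a(|z|)j_{\theta_*}(z)$, so \eqref{bias} gives
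\[
\hat\mu(f)=\alpha^{-1}\int\Phi(z)\,j_{\theta_*}(z+\theta_*)\,dz=\frac{r(\theta_*)\vp(\theta_*)}{\alpha}.
\]
Hence $w(\C_i)=|\C_i|\,r(\theta_*)\vp(\theta_*)/\alpha+o(n^{2/3})$ in probability.

Now run the graph process on to step $m(\lambda_q)$, keeping the vertex sets $\C_i$ fixed. By Lemma \ref{good}(a), the total weight stays equal to $nr(\theta_*)(1+o(1))$, and $D_l=O(n)$. As long as $w(\C_i)=O(n^{2/3})$, each new edge touches $\C_i$ with probability $O(n^{-1/3})$ and changes its weight by at most $2A$. So the weights $w(\C_i)$ change by $o(n^{2/3})$ in probability. The pairs in $\C_i\times\C_j$ that are already joined have negligible weight.

Let $x_i$ be the rescaled mass of $\C_i$. At each step, an edge between $\C_i$ and $\C_j$ therefore arrives with conditional probability
\[
\frac{2w(\C_i)w(\C_j)}{n^2r(\theta_*)^2}(1+o(1))=2\vp(\theta_*)^2\beta^{-2/3}\,x_ix_j\,n^{-2/3}(1+o(1)).
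\]
On the time scale $\lambda'$, and given the masses, these arrivals converge to independent Poisson processes of rates $x_ix_j$.

Let $\tilde{\mathbf x}^{n,k}(\lambda)$ be the ordered masses obtained by merging $\C_1,\dots,\C_k$ along these edges only. As $n\to\infty$, the vector $(\tilde{\mathbf x}^{n,k}(\lambda_i))_{i\le q}$ converges to the multiplicative coalescent started from the $k$ largest blocks of $\mathbf x(\lambda_1')$ and observed at the times $\lambda_i'$. By the Feller property, this converges to $(\mathbf x(\lambda_i'))_{i\le q}$ as $k\to\infty$.

For each $i$ we have $\|\mathbf x^n(\lambda_i)\|_2\ge\|\tilde{\mathbf x}^{n,k}(\lambda_i)\|_2$. By Theorem \ref{main} and the previous paragraph, both sides converge in law to $\|\mathbf x(\lambda_i')\|_2$ as $n\to\infty$ and then $k\to\infty$. Two ordered random variables with the same limit law differ by $o(1)$ in probability. By \eqref{l17}, $\|\mathbf x^n(\lambda_i)-\tilde{\mathbf x}^{n,k}(\lambda_i)\|_2\to0$ in probability, which proves the theorem.
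\end{proof}

\end{document}
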